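\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\G}{\Gamma}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title[]{Pluricanonical forms on modular towers and applications to the Mumford--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mumford--Tate conjecture holds, with finitely many possible exceptions,
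for the abelian varieties of given dimension over number fields of bounded degree
whose adjoint Mumford--Tate group is simple.
This follows from a uniform open image theorem over bases of any dimension.
The proof combines a construction of pluricanonical forms on covers of high level
with the recent solution of the Bombieri--Lang conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

A main reason to study the birational type of subvarieties of modular varieties is arithmetic.
A point with small Galois image lifts to rational points on covers of high level,
and Lang's conjectures say that such points are scarce when the covers and their subvarieties are of general type.
In this article we apply this principle to the Mumford--Tate conjecture.

Let $A$ be an abelian variety over a number field $K\subset\C$.
Let $G_A$ be the Mumford--Tate group of $H^1(A_\C,\Q)$,
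and $G_{A,\ell}$ be the identity component of the Zariski closure of the image of
${\rm Gal}(\bar K/K)$ in ${\rm GL}(H^1(A_\C,\Q_\ell))$.
Deligne \cite{De} proved that $G_{A,\ell}\subset G_A\otimes\Q_\ell$.
The Mumford--Tate conjecture asserts equality.
Its validity does not depend on $\ell$ (\cite{LP} Theorem 4.3).
Each simple ideal of $\Lie G_A^{\rm der}$ is a $\Q$-Hodge structure of weight $0$,
which we call an \textit{adjoint factor} of $A$.

We write $\mathcal{S}(g,d)$ for the class of $g$-dimensional abelian varieties
over number fields $K\subset\C$ with $[K:\Q]\le d$.
Neither $K$ nor a polarization degree is fixed.
Our main result is the following.

\begin{theorem}[\S\ref{ssec: MT}]\label{thm: MT}
Fix $g,d\ge1$.

(1) Up to isomorphism over $\C$, at most finitely many $A\in\mathcal{S}(g,d)$
with $G_A^{\rm ad}$ simple over $\Q$ violate the Mumford--Tate conjecture.
The simplicity condition holds whenever ${\rm End}(A_\C)=\Z$.

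(2) There is a finite set $\mathcal{E}$ of $\Q$-Hodge structures such that the conjecture holds
for every $A\in\mathcal{S}(g,d)$ having no adjoint factor isomorphic to a member of $\mathcal{E}$.

(3) There are finitely many members of $\mathcal{S}(g,d)$ such that
the conjecture for them implies the conjecture for all of $\mathcal{S}(g,d)$.
\end{theorem}

When the conjecture holds for $A$, the Tate classes on all powers of $A$ are spanned by Hodge classes.
So outside the above exceptions the Hodge and Tate conjectures for these powers are equivalent.

We deduce Theorem \ref{thm: MT} from a statement about arbitrary families.
Let $S$ be a smooth quasi-projective variety over a number field $k\subset\C$.
By an \textit{arithmetic variation} on $S$ we mean a torsion-free lisse $\Z_\ell$-sheaf $\LL$
whose restriction to $S(\C)$ is $\V\otimes\Z_\ell$ for a polarizable variation $\V$ of pure $\Z$-Hodge structure.
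The cohomology of a smooth projective family, modulo torsion, is an example.
For a connected subvariety $Y\subset S$, let $\Pi_Y$ be the image of the \'etale fundamental group $\pi_1(Y)$
acting on a stalk of $\LL$.
For a closed point $s\in Y$, the subgroup $\Pi_s\subset\Pi_Y$ is the Galois image at $s$.

\begin{theorem}[\S\ref{sec: points}]\label{thm: open}
Let $\LL$ be an arithmetic variation on $S$ and let $d\ge1$.
There exist a constant $c$ and finitely many smooth irreducible locally closed subvarieties
$Y_1,\dots,Y_r\subset S$ such that every closed point $s\in S$ of degree $\le d$ over $k$
lies on some $Y_j$ with
\[
[\Pi_{Y_j}:\Pi_s]\le c .
\]
\end{theorem}

This also applies to motives that do not come from abelian varieties.
Recall that a point of $S(\C)$ is \textit{Hodge generic} if its Mumford--Tate group is the generic one.

\begin{corollary}[\S\ref{ssec: general}]\label{cor: general}
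Suppose that $S_\C$ is connected and that the generic Mumford--Tate group $G$ of $\V$ has $\Q$-simple adjoint group.
Then the Hodge generic points $s$ of degree $\le d$ for which the Zariski closure of $\Pi_s$ does not contain $G^{\rm der}$
lie on finitely many connected subvarieties of $S_\C$ on which the period map is constant.
\end{corollary}

For instance, the Mumford--Tate conjecture holds for all but finitely many Hodge generic smooth hypersurfaces
of given dimension and given degree $\ge4$ over number fields of degree $\le d$.
The corollary also covers Shimura varieties of exceptional type (Example \ref{ex: examples}).

The Diophantine input of these results is the Bombieri--Lang conjecture, in the following form.

\begin{theorem}[\cite{OAI} Theorems C(i) and 14.1]\label{thm: BL}
Let $K$ be a finitely generated field of characteristic $0$,
and $W$ be a geometrically integral projective variety of general type over $K$ with $\dim W>0$.
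Then $W(K)$ is not Zariski dense in $W$.
\end{theorem}

The reference \cite{OAI} is a preprint of December 2026.
Another proof has been announced by Alp\"oge and a collaborator.
We use Theorem \ref{thm: BL} as a black box, in the form reproduced in \cite{Ds} \S2, and have not checked its proof.
It enters once, in \S\ref{ssec: rational}.
Theorems \ref{thm: MT}, \ref{thm: open} and Corollary \ref{cor: general} depend on it,
while \S\ref{sec: forms} and \S\ref{sec: towers} do not.
Our argument is not effective, and it does not show that the finite set in Theorem \ref{thm: MT} (1) is empty.

Earlier work on the Mumford--Tate conjecture has mostly followed two lines.
The first is group-theoretic, and proves the conjecture when the dimension, the endomorphisms or the type of $G_A$
leave no room for a smaller group (Serre, Pink \cite{Pi}, Vasiu \cite{Va} etc).
It stops already at fourfolds with ${\rm End}(A_\C)=\Z$.
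The second is specialization in families.
Serre (\cite{Se} \S10.6) showed that the rational points where the Galois image drops form a thin set,
which may well be Zariski dense.
Cadoret and Tamagawa \cite{CT1}, \cite{CT2} proved Theorem \ref{thm: open} when $S$ is a curve,
for a larger class of sheaves, by using the theorems of Faltings.
We follow their strategy, in particular their passage from small Galois images to a tower of covers.

In higher dimension, Abramovich and V\'arilly-Alvarado \cite{AV} combined Lang's conjecture with Noetherian induction
to bound full level structures on abelian varieties.
Brunebarbe \cite{Br1}, \cite{Br2} proved that subvarieties become of general type at high full level,
and Ma \cite{Ma} obtained effective results of this kind for orthogonal modular varieties.
Full level structures do not suffice for us.
We need the towers attached to arbitrary closed non-open subgroups of the $\ell$-adic monodromy group.
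In such a tower some boundary components may stay unramified, and torsion may persist at every level.

\subsection{Outline of the proof}

Our model is the low slope criterion of Gritsenko--Hulek--Sankaran \cite{GHS} and Ma \cite{Ma}.
We start from a pluricanonical form with logarithmic poles,
and cancel the poles by a section of small degree with high vanishing order.
The reflective, cusp and elliptic obstructions of \cite{Ma} are treated together:
poles occur only along divisors with nontrivial local monodromy.
Such a divisor either lies deep in the boundary,
or has its center in a locus that accounts for a small proportion of the sheets of the cover.
In the first case the equation of the boundary already vanishes to high order.
The second case is handled by a dimension count, in the spirit of Tai \cite{Ta}.

In \S\ref{sec: forms} we carry out this construction.
In \S\ref{sec: towers} we apply it to $\ell$-adic towers.
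In \S\ref{sec: points} we prove Theorem \ref{thm: open},
and in \S\ref{sec: MT} we derive the results on Mumford--Tate groups.

\section{Pluricanonical forms on covers of high level}\label{sec: forms}

In this section we work over $\C$.
Let $B$ be a smooth connected quasi-projective variety of dimension $b>0$.
Let $\V$ be a polarized variation of $\Z$-Hodge structure on $B$ whose period map is generically immersive,
and $\G$ be its monodromy group.
We consider a sequence of finite-index subgroups $\G_n\subset\G$ satisfying Farber's condition
\begin{equation}\label{eqn: Farber}
\lim_{n\to\infty}\frac{\#\{x\in\G/\G_n \mid \gamma x=x\}}{[\G:\G_n]}=0
\qquad\text{for every }\gamma\ne1\text{ in }\G .
\end{equation}
Let $B_n\to B$ be the connected \'etale cover defined by $\G_n$.

\begin{proposition}\label{prop: general type}
The variety $B_n$ is of general type for all large $n$.
\end{proposition}

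Here general type refers to a smooth projective model.

\subsection{Local monodromy}

We fix a smooth projective compactification $\bar B$ of $B$
whose boundary $D=\sum D_i$ is a simple normal crossing divisor.
We also fix a very ample divisor $H$ on $\bar B$ such that $H-D$ has a nonzero section
and every $H+D_i$ is base point free.
Pullbacks of $H$ are again denoted by $H$.

By a \textit{divisor over} $\bar B$ we mean a prime divisor $E$ on a smooth variety $X$
equipped with a dominant generically finite morphism $X\to\bar B$.
We identify $E$ with the corresponding valuation of $\C(X)$.
A small loop around a general point of $E$ defines the \textit{local monodromy} $\gamma_E\in\G$, up to conjugacy.
Suppose that $E'$ extends $E$ to a finite extension of $\C(X)$ with ramification index $e$.
Then $\gamma_{E'}$ is conjugate to $\gamma_E^e$.
For a nonzero rational section $\eta$ of $mK_X+jH$, the Hurwitz formula gives
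\begin{equation}\label{eqn: Hurwitz}
\ord_{E'}(\eta)+m=e\,(\ord_E(\eta)+m).
\end{equation}

\begin{lemma}\label{lem: form}
There exist $m_0>0$ and a nonzero rational section $\eta$ of $m_0K_{\bar B}-H$
such that every divisor $E$ over $\bar B$ satisfies
\[
\ord_E(\eta)\ge-m_0,\qquad\text{and}\qquad \ord_E(\eta)\ge0\ \text{ if }\gamma_E=1.
\]
Here $\eta$ is pulled back as a twisted pluricanonical form.
\end{lemma}

\begin{proof}
Let $\G(3)\subset\G$ be the kernel of reduction modulo $3$,
and $B'\to B$ be the corresponding Galois cover, with group $F$.
The group $\G(3)$ is torsion-free, and the local monodromies on $B'$ are unipotent.
Take a smooth projective compactification $X'\to\bar B$ of $B'$ with simple normal crossing boundary.
Let $D'$ be the union of the boundary components with nontrivial local monodromy.
The variation extends over $X'-D'$ (\cite{Sc}).
Since its period map is generically immersive, $K_{X'}+D'$ is big (\cite{Zu}, \cite{BC}).
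Hence $m(K_{X'}+D')-H$ has a nonzero section $\eta'$ for some $m>0$.

Let $E'$ be a divisorial valuation of $\C(B')$.
We have $\ord_{E'}(\eta')\ge-m$, because logarithmic forms pull back to logarithmic forms.
If the center of $E'$ on $X'$ is not contained in $D'$, then $\ord_{E'}(\eta')\ge0$.
If it is contained in $D'$, then $\gamma_{E'}=\exp(\sum a_iN_i)$ with all $a_i>0$,
where the $N_i\ne0$ are the monodromy logarithms of the components of $D'$ containing the center.
All positive combinations of the $N_i$ have the same weight filtration (\cite{CK}).
If one of them were zero, they would all be zero, which is absurd.
So $\gamma_{E'}\ne1$ in this case.
Thus $\ord_{E'}(\eta')\ge0$ whenever $\gamma_{E'}=1$.

The $F$-conjugates of $\eta'$ have the same two properties.
Their product descends to $B$.
We multiply it by a nonzero section of $(|F|-1)H$ to obtain $\eta$, with $m_0=m|F|$.
The assertion then holds for all divisorial valuations of $\C(B')$.

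Now let $E$ be a divisor on any $X\to\bar B$.
Extend it to a valuation $E''$ of a compositum of $\C(X)$ and $\C(B')$,
and let $E'$ be the restriction of $E''$ to $\C(B')$.
Applying \eqref{eqn: Hurwitz} twice gives $\ord_E(\eta)\ge-m_0$.
Suppose that $\gamma_E=1$.
Then $E''$ is unramified over $E$ and $\gamma_{E''}=1$.
Since $\G(3)$ is torsion-free, we have $\gamma_{E'}=1$.
Therefore $\eta$ is regular along $E'$, hence along $E''$, and hence along $E$.
\end{proof}

\subsection{Sections of low slope}

Let $\pi\colon\bar B_n\to\bar B$ be the normalization of $\bar B$ in $B_n$.
It has degree $\delta_n=[\G:\G_n]$.
By a \textit{divisor of} $B_n$ we mean a divisorial valuation of $\C(B_n)$.

\begin{lemma}\label{lem: slope}
Let $C$ be a positive integer.
For all large $n$, there exist $m>0$ and a nonzero section $\sigma$ of $2mH$ on $\bar B_n$
such that $\ord_E(\sigma)\ge Cm$ for every divisor $E$ of $B_n$ with $\gamma_E\ne1$.
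\end{lemma}

\begin{proof}
We first recall the local structure of $\pi$.
Take a polydisc in $\bar B$ on which $D$ is given by $z_1\cdots z_j=0$.
Each connected component of its inverse image is a quotient of the cover
$w_i^e=z_i$ $(1\le i\le j)$ by a subgroup of $\mu_e^j$, for some $e$.
Hence $\pi_*\mathcal{O}_{\bar B_n}$ is locally a direct summand of a free module, and $\pi$ is flat.

By a \textit{stratum} we mean a connected component $\Sigma$ of $\bigcap_{i\in I}D_i$ for a nonempty set $I$.
Let $\Sigma^\circ$ be the complement in $\Sigma$ of the other components of $D$.
By the local description, every point of $\pi^{-1}(\Sigma)$ has a neighborhood in $\pi^{-1}(\Sigma)$
in which $\pi^{-1}(\Sigma^\circ)$ is connected and dense.
So the connected components of $\pi^{-1}(\Sigma)$ are the closures of those of $\pi^{-1}(\Sigma^\circ)$.

Near $x\in\Sigma^\circ$ the local fundamental group of $B$ is $\Z^I$.
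We write $\gamma^a\in\G$ for the monodromy of $a\in\Z^I$, and $|a|=\sum a_i$.
The points of $\pi^{-1}(x)$ correspond to the $\Z^I$-orbits on $\G/\G_n$,
and the local degree of $\pi$ is the size of the orbit.
We call a point of $\pi^{-1}(x)$ \textit{narrow} if there is $a\in\Z_{>0}^I$ such that
\[
|a|<C,\qquad \gamma^a\ne1,\qquad \gamma^a\text{ fixes an element of the orbit.}
\]
As $\Z^I$ is abelian, $\gamma^a$ then fixes the whole orbit.
Being narrow is a locally constant condition on $\pi^{-1}(\Sigma^\circ)$.
The narrow points therefore determine an open and closed subscheme $Z_\Sigma$
of the scheme-theoretic inverse image $\pi^{-1}(\Sigma)$.
It is finite and flat over $\Sigma$.
Its degree can be computed at one point $x\in\Sigma^\circ$, chosen independently of $n$.
There are only finitely many pairs $(\Sigma,a)$ with $|a|<C$, so \eqref{eqn: Farber} gives
\begin{equation}\label{eqn: narrow}
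\deg(Z_\Sigma/\Sigma)\le\varepsilon_n\delta_n\quad\text{for all }\Sigma,
\qquad\text{where }\varepsilon_n\to0 .
\end{equation}

Let $\mathcal{I}_\Sigma$ be the ideal of $\Sigma$.
We look for a section $\sigma_1$ of $mH$ on $\bar B_n$ that belongs to
$\mathcal{I}_\Sigma^{Cm}\mathcal{O}_{\bar B_n}(mH)$ near $Z_\Sigma$ for every $\Sigma$.
We filter by the powers of $\mathcal{I}_\Sigma$.
By flatness, the number of linear conditions imposed by $\Sigma$ is at most
\[
\sum_{u\in\Z_{\ge0}^I,\ |u|<Cm}h^0\Bigl(Z_\Sigma,\ \pi^*\bigl(mH-\sum u_iD_i\bigr)\Bigr)
\ \le\ (Cm)^{|I|}\,h^0\bigl(Z_\Sigma,(C+1)mH\bigr).
\]
The inequality follows by multiplying with a section of the base point free divisor $CmH+\sum u_iD_i$
that is not identically zero on $\Sigma$.
We fix $n$ and let $m\to\infty$.
By \eqref{eqn: narrow} and the asymptotic Riemann--Roch formula, the total number of conditions is at most
\[
\varepsilon_n\delta_n(C+1)^b\sum_\Sigma(H^{\dim\Sigma}\cdot\Sigma)\,m^b+o(m^b).
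\]
On the other hand,
\[
h^0(\bar B_n,mH)=\delta_n\frac{H^b}{b!}\,m^b+o(m^b).
\]
In both formulas the intersection numbers are taken on $\bar B$, and do not depend on $n$.
Hence, once $\varepsilon_n$ is small, a nonzero $\sigma_1$ exists for $m$ large.

Let $\sigma_D$ be a nonzero section of $H$ on $\bar B$ vanishing on $D$, and put $\sigma=\sigma_1\sigma_D^m$.
Let $E$ be a divisor of $B_n$ with $\gamma_E\ne1$.
The generic point of its center on $\bar B$ lies in $\Sigma^\circ$ for some stratum $\Sigma$.
Put $a_i=\ord_E(D_i)>0$ for $i\in I$.
If $|a|\ge C$, then $\ord_E(\sigma_D^m)\ge Cm$.
Suppose that $|a|<C$.
A small loop around $E$ is a closed lift to $B_n$ of the loop $a\in\Z^I$,
and $\gamma^a$ is conjugate to $\gamma_E\ne1$.
So a general point of $E$ maps to a narrow point.
It follows that $\ord_E(\sigma_1)\ge Cm$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: general type}]
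Take $\eta,m_0$ as in Lemma \ref{lem: form}, and $\sigma,m$ as in Lemma \ref{lem: slope} with $C=3m_0$.
Let $X_n\to\bar B_n$ be a resolution.
Then $\eta^{3m}\sigma$ is a nonzero rational section of $3mm_0K_{X_n}-mH$.
It is regular along the prime divisors $E\subset X_n$ with $\gamma_E=1$.
Along the others it has order at least $-3mm_0+Cm=0$.
Hence it is holomorphic.
Since $H$ is big on $X_n$, so is $K_{X_n}$.
\end{proof}

\section{$\ell$-adic towers}\label{sec: towers}

In this section we show that Proposition \ref{prop: general type} applies to a quotient of every infinite $\ell$-adic tower.
Let $T$ be a smooth connected quasi-projective complex variety,
and $\V$ be any polarizable variation of $\Z$-Hodge structure on $T$.
Let $V$ be a fiber of $\V$, let $\G\subset{\rm GL}(V)$ be the monodromy group,
and let $\bar\G$ be its closure in ${\rm GL}(V\otimes\Z_\ell)$.

\begin{proposition}\label{prop: tower}
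Let $U_1\supset U_2\supset\cdots$ be open subgroups of $\bar\G$ whose intersection $U_\infty$ is not open.
Let $T_n\to T$ be the cover defined by $\G\cap U_n$.
Then, for large $n$, there is a dominant rational map from $T_n$ to a variety of general type of positive dimension.
\end{proposition}

\subsection{Monodromy and Mumford--Tate groups}\label{ssec: monodromy}

We trivialize $\V$ on the universal cover $\tilde T$.
Let $G\subset{\rm GL}(V_\Q)$ be the generic Mumford--Tate group.
It contains the Mumford--Tate group $G_t$ of every $t\in\tilde T$.
Let $M$ be the identity component of the Zariski closure of $\G$.
We use the following facts.

\begin{itemize}
\item[(a)] $M$ is a normal subgroup of $G^{\rm der}$ (\cite{An} Theorem 1).
In particular, $\m=\Lie M$ is semisimple and its ideals are $G$-stable.
\item[(b)] $G=G_tM$ for every $t$. If $M$ is trivial, the period map is constant.
\item[(c)] $\Lie\bar\G=\m_\ell$, where the subscript $\ell$ means $\otimes\,\Q_\ell$.
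\end{itemize}

For (b), we may assume $\G\subset M$ after passing to a finite cover.
A faithful representation of $G/M$ then gives a sum of polarizable variations with trivial monodromy.
It is constant by the theorem of the fixed part (\cite{Sc}).
So the image of $G_t$ in $G/M$ does not depend on $t$, and equals $G/M$.

For (c), the subalgebra $\Lie\bar\G\subset\m_\ell$ is $\G$-stable, hence an ideal.
It is therefore the Lie algebra of a connected normal subgroup $N\subset M_{\Q_\ell}$.
The image of $\G\cap M$ in $M_{\Q_\ell}/N$ is finite and Zariski dense, so $N=M_{\Q_\ell}$.

\subsection{Proof of Proposition \ref{prop: tower}}

We call an ideal of $\m_\ell$ \textit{rational} if it has the form $\mathfrak{a}_\ell$ for an ideal $\mathfrak{a}\subset\m$.
There are finitely many rational ideals.
They are permuted by $\G$, and hence by $\bar\G$.
Put $\h=\Lie U_\infty$, so that $\h\ne\m_\ell$ by (c).
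Let $\mathfrak{n}_\ell$ be the largest rational ideal contained in $\h$.
We write $\m=\mathfrak{n}\oplus\m'$ as a sum of ideals, with $\m'\ne0$.

The stabilizer of $\mathfrak{n}_\ell$ in $\bar\G$ is open and contains $U_\infty$.
By compactness it contains some $U_n$.
After replacing $T$ by that $T_n$, we may assume that $\G$ preserves $\mathfrak{n}$ and $\m'$.
By (a), the lattice $\m'\cap{\rm End}(V)$ defines a polarizable subvariation $\V'\subset{\rm End}(\V)$.

Let $\G'$, $P$, $U_n'$, $U_\infty'$ be the images of $\G$, $\bar\G$, $U_n$, $U_\infty$ in ${\rm Aut}(\m'_\ell)$.
Then $\G'$ is the monodromy group of $\V'$, it is dense in $P$, and $\bigcap U_n'=U_\infty'$.
We have $\Lie P=\m'_\ell$, and the adjoint action of $P$ is its given action on $\m'_\ell$.
The subalgebra $\h'=\Lie U_\infty'=\h\cap\m'_\ell$ contains no nonzero rational ideal.
We put $\G_n'=\G'\cap U_n'$.

\begin{lemma}\label{lem: Farber}
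The subgroups $\G_n'\subset\G'$ satisfy \eqref{eqn: Farber}.
\end{lemma}

\begin{proof}
Let $\gamma\in\G'$ with $\gamma\ne1$.
The proportion of its fixed points on $\G'/\G_n'=P/U_n'$ is the normalized Haar measure of
$\{p\in P\mid p^{-1}\gamma p\in U_n'\}$.
This converges to the measure of
\[
\Omega=\{p\in P\mid p^{-1}\gamma p\in U_\infty'\}.
\]
The closed subgroup $U_\infty'$ is an analytic submanifold of $P$,
so $\Omega$ is locally the zero set of analytic functions.
If $\Omega$ had positive measure, it would thus contain $P_1p_0$ for some open subgroup $P_1\subset P$ and some $p_0\in P$.

For $p\in P_1p_0$ and $u\in P_1$, both $p$ and $up$ would lie in $\Omega$,
so $\gamma^{-1}u^{-1}\gamma u\in pU_\infty'p^{-1}$.
Differentiating at $u=1$, we obtain
\[
(1-\gamma^{-1})\,\m'_\ell\ \subset\ \bigcap_{p\in P_1p_0}p\,\h'.
\]
The right side is $P_1$-stable, so it is an ideal.
It therefore contains $\mathfrak{a}_\ell$,
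where $\mathfrak{a}\ne0$ is the ideal of $\m'$ generated by $(1-\gamma^{-1})\m'$.
Then $p_0^{-1}\mathfrak{a}_\ell$ is a nonzero rational ideal contained in $\h'$, a contradiction.
\end{proof}

\begin{lemma}\label{lem: descent}
After shrinking $T$, the variation $\V'$ is the pullback, by a dominant morphism $T\to B$,
of a variation with monodromy group $\G'$ and generically immersive period map on a smooth variety $B$ of positive dimension.
\end{lemma}

\begin{proof}
The group $\G'$ has no nontrivial finite normal subgroup.
Indeed, an element $\phi$ of such a subgroup commutes with a finite-index subgroup of $\G'$,
hence with ${\rm ad}(v)$ for all $v\in\m'$.
Then ${\rm ad}(\phi v)={\rm ad}(v)$, and so $\phi=1$.

By \cite{BBT} Theorem 1.1, the period map of $\V'$ is the composite of a dominant morphism $T\to J$
to a quasi-projective variety and a closed analytic embedding.
Let $B$ be a smooth model of the algebraic closure of $\C(J)$ in $\C(T)$.
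We shrink $T$ and $B$ so that $T\to B$ is a smooth morphism and a topological fiber bundle with connected fibers.
This does not change the monodromy group.

The period map is constant on each fiber.
So the monodromy group of a fiber preserves a polarized $\Z$-Hodge structure, and is finite.
It is also normal in $\G'$, hence trivial.
Thus the local system and its Hodge filtration descend to $B$.
The period map of $B$ is generically finite onto $J$, hence generically immersive.
Finally $\dim B>0$, because $\G'$ is infinite.
\end{proof}

By these two lemmas and Proposition \ref{prop: general type},
the cover $B_n\to B$ defined by $\G_n'$ is of general type for large $n$.
Since $\G\cap U_n$ maps into $\G_n'$, the variety $T_n$ dominates $B_n$.
This proves Proposition \ref{prop: tower}. \qed

\section{Points of bounded degree}\label{sec: points}

In this section we prove Theorem \ref{thm: open}.
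In \S\ref{ssec: rational} we treat rational points, and in \S\ref{ssec: degree} we reduce the general case to them.
A sequence of closed points of an irreducible variety is called \textit{generic}
if every proper closed subset contains only finitely many of its terms.
Indices of subgroups are allowed to be infinite.

\subsection{Rational points}\label{ssec: rational}

\begin{proposition}\label{prop: rational}
Let $T$ be a smooth geometrically connected quasi-projective variety over $k$ with an arithmetic variation.
There is no generic sequence $t_i\in T(k)$ with $[\Pi_T:\Pi_{t_i}]\to\infty$.
\end{proposition}

\begin{proof}
Suppose that there is such a sequence.
Put $\Pi=\Pi_T$, and choose a representative $\Pi_i\subset\Pi$ of the conjugacy class of $\Pi_{t_i}$.
The image of the geometric fundamental group is the closure $\bar\G$ of the monodromy group on $T(\C)$.
It is normal in $\Pi$, and $\Pi_i\bar\G=\Pi$ because $t_i$ is $k$-rational.

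Let $\Pi(n)\subset\Pi$ be the kernel of reduction modulo $\ell^n$.
Each $\Pi/\Pi(n)$ has finitely many subgroups.
After passing to a diagonal subsequence, there are open subgroups $Q_n\subset\Pi$ with
\[
\Pi_i\,\Pi(n)=Q_n\qquad\text{for all }i\ge n .
\]
We have $Q_{n+1}\Pi(n)=Q_n$ and $Q_n\bar\G=\Pi$.
By compactness, $Q=\bigcap Q_n$ satisfies $Q\Pi(n)=Q_n$ and $Q\bar\G=\Pi$.

We claim that $Q$ is not open.
The Frattini subgroup of a compact $\ell$-adic Lie group is open (\cite{Se} \S10.6).
If $Q$ were open, its Frattini subgroup would thus contain some $\Pi(n)$.
For $i\ge n$ we would have $\Pi_i\Pi(n)=Q_n=Q$, and hence $\Pi_i=Q$.
This contradicts $[\Pi:\Pi_i]\to\infty$.

It follows that $Q\cap\bar\G$ has infinite index in $\bar\G$.
Let $T_n\to T$ be the finite \'etale cover defined by $Q_n$.
It is geometrically connected, and $T_{n,\C}$ is the cover defined by $U_n=Q_n\cap\bar\G$.
By Proposition \ref{prop: tower}, for some $n$ there is a dominant rational map $T_{n,\C}\dashrightarrow W$
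to a smooth projective variety of general type of positive dimension.
This map and $W$ are defined over a finitely generated field $K\supset k$.

For $i\ge n$ we have $\Pi_i\subset Q_n$, so $t_i$ lifts to $T_n(k)$.
Hence $T_n(k)$ is Zariski dense in $T_n$, and $W(K)$ is Zariski dense in $W$.
This contradicts Theorem \ref{thm: BL}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: open}}\label{ssec: degree}

By Noetherian induction, it suffices to prove the following for every smooth irreducible locally closed $Y\subset S$:
there is a nonempty open subset of $Y$ on which $[\Pi_Y:\Pi_s]$ is bounded as $s$ runs over the closed points of degree $\le d$.

Suppose that this fails.
Then $\dim Y>0$ and $\LL\ne0$.
As $Y$ has only countably many closed subsets,
there is a generic sequence of closed points $s_i\in Y$ with $[\Pi_Y:\Pi_{s_i}]\to\infty$,
all of the same degree $e\le d$.

Let $Y^{(e)}$ be the open subset of the $e$-th symmetric power of $Y$ that parametrizes $e$ distinct points.
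Each $s_i$ defines a point $t_i\in Y^{(e)}(k)$.
Choose a minimal closed subset of $Y^{(e)}$ containing infinitely many $t_i$, and let $T$ be its smooth locus.
Then $T$ is irreducible, and after passing to a subsequence $(t_i)$ is a generic sequence in $T$.
Being smooth and connected with a rational point, $T$ is geometrically connected.

The universal subscheme gives a finite \'etale morphism $q\colon T'\to T$ of degree $e$ and a morphism $p\colon T'\to Y$.
The fiber $q^{-1}(t_i)$ is the single closed point $s_i$, so $T'$ is connected.
The morphism $p$ is dominant because the $s_i$ are dense in $Y$.
Hence the image of $\pi_1(T')\to\pi_1(Y)$ has some finite index $c_0$.

Consider the arithmetic variation $\LL'=q_*p^*\LL$ on $T$.
It corresponds to the representation of $\pi_1(T)$ induced from the subgroup $\pi_1(T')$.
The kernel $N$ of this representation is contained in $\pi_1(T')$ and acts trivially on $p^*\LL$.
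Let $\Delta_i\subset\pi_1(T)$ be the image of the Galois group of $t_i$.
Then $\Delta_i\cap\pi_1(T')$ is the image of the Galois group of $s_i$, and
\[
[\pi_1(T):\Delta_iN]\ \ge\ [\pi_1(T'):(\Delta_i\cap\pi_1(T'))N]\ \ge\ c_0^{-1}[\Pi_Y:\Pi_{s_i}].
\]
The left side is the index $[\Pi_T:\Pi_{t_i}]$ for $\LL'$, and the right side tends to infinity.
This contradicts Proposition \ref{prop: rational}. \qed

\section{Galois images and Mumford--Tate groups}\label{sec: MT}

In this section we prove Theorem \ref{thm: MT} and Corollary \ref{cor: general}.
In the situation of Theorem \ref{thm: open},
let $\mathcal{Y}$ be the finite set of connected components of the complex varieties $Y_{j,\C}$.
For $Y\in\mathcal{Y}$, let $M_Y\subset G_Y$ be the groups of \S\ref{ssec: monodromy} for $\V|_Y$.
To each complex point $s$ lying over a closed point of degree $\le d$ we assign an index $j$ as in Theorem \ref{thm: open},
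and the component $Y\in\mathcal{Y}$ of $Y_{j,\C}$ through $s$.

Let $G_{s,\ell}$ be the identity component of the Zariski closure of $\Pi_s$.
Since $\Pi_s$ has finite index in $\Pi_{Y_j}$, this is also the identity component of the Zariski closure of $\Pi_{Y_j}$.
In particular, $\dim G_{s,\ell}$ depends only on $Y$, and
\begin{equation}\label{eqn: contain}
M_Y\otimes\Q_\ell\ \subset\ G_{s,\ell}.
\end{equation}

\subsection{Proof of Theorem \ref{thm: MT}}\label{ssec: MT}

Fix a prime $\ell$.
Let $S$ be the fine moduli space over $k=\Q(\zeta_3)$ of principally polarized abelian varieties of dimension $8g$
with symplectic level $3$ structure.
Let $\LL$ be the first cohomology of the universal family.

Let $A\in\mathcal{S}(g,d)$.
By Zarhin's trick \cite{Za}, $A'=(A\times A^\vee)^4$ has a principal polarization.
It acquires a level $3$ structure over an extension whose degree is bounded in terms of $g$.
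So $A'$ defines a point $s$ of $S$ whose degree is bounded in terms of $g$ and $d$.
We apply Theorem \ref{thm: open} with this bound, and obtain $Y\in\mathcal{Y}$ as above.

Since $A'$ is isogenous to $A^8$, we may identify $G_A$ with $G_s$ and $G_{A,\ell}$ with $G_{s,\ell}$.
By \eqref{eqn: contain} and Deligne's inclusion, we have $M_Y\subset G_A$.
Then \S\ref{ssec: monodromy} (b) gives
\begin{equation}\label{eqn: generic}
G_A=G_Y.
\end{equation}

We first prove (3).
The conjecture holds for $A$ if and only if $\dim G_{A,\ell}=\dim G_A$.
Both numbers depend only on $Y$.
So it suffices to choose one $A$ for each $Y\in\mathcal{Y}$ that occurs.

Next we observe that
\begin{equation}\label{eqn: criterion}
\text{the conjecture holds for $A$ if }M_Y=G_A^{\rm der}.
\end{equation}
Indeed, $G_{A,\ell}$ then contains the derived group of $G_A\otimes\Q_\ell$ by \eqref{eqn: contain}.
It always contains the connected center of $G_A\otimes\Q_\ell$ (\cite{Va} Theorem 1.3.1, see also \cite{UY}).
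These two subgroups generate $G_A\otimes\Q_\ell$.

To prove (2), write $\Lie G_Y^{\rm der}=\Lie M_Y\oplus\mathfrak{c}_Y$ as a sum of ideals.
The group $M_Y$ acts trivially on $\mathfrak{c}_Y$.
By the theorem of the fixed part, the Hodge structure on $\mathfrak{c}_Y$ is constant on the universal cover of $Y$.
Let $\mathcal{E}$ be the finite set of Hodge structures given by the simple ideals of the $\mathfrak{c}_Y$, for $Y\in\mathcal{Y}$.
By \eqref{eqn: generic}, every simple ideal of $\mathfrak{c}_Y$ is an adjoint factor of $A$.
If $A$ has no adjoint factor in $\mathcal{E}$, then $\mathfrak{c}_Y=0$, and \eqref{eqn: criterion} applies.

To prove (1), suppose that $G_A^{\rm ad}$ is $\Q$-simple and that $A$ violates the conjecture.
By \eqref{eqn: generic} and \eqref{eqn: criterion},
$M_Y$ is a proper connected normal subgroup of $G_A^{\rm der}$, so it is trivial.
The period map is then constant on $Y$.
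Since $Y$ is a connected subvariety of the moduli space, it is a point.
This leaves finitely many possibilities for $A'_\C$.
An abelian variety has only finitely many abelian subvarieties up to isomorphism (\cite{LOZ}),
so there are finitely many possibilities for $A_\C$.

Finally, we recall why $G_A^{\rm ad}$ is $\Q$-simple when ${\rm End}(A_\C)=\Z$.
In this case $H^1(A_\C,\C)$ is a faithful irreducible representation of $G_{A,\C}$ of dimension $\ge2$.
So $G_A^{\rm der}$ is nontrivial,
and the representation is a tensor product of nontrivial representations of the simple factors of its complex Lie algebra.
The Hodge cocharacter has only two weights, so it projects nontrivially to at most one of these factors.
By the minimality of $G_A$, it projects nontrivially to every $\Q$-simple factor of $G_A^{\rm ad}$.
Hence there is only one such factor. \qed

\subsection{General families}\label{ssec: general}

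\begin{proof}[Proof of Corollary \ref{cor: general}]
Let $s$ be a Hodge generic point of degree $\le d$, and $Y\in\mathcal{Y}$ be the component assigned to it.
From $G=G_s\subset G_Y\subset G$ we get $G_Y=G$.
By \S\ref{ssec: monodromy} (a), $M_Y$ is either $G^{\rm der}$ or trivial.
In the first case $G_{s,\ell}$ contains $G^{\rm der}\otimes\Q_\ell$ by \eqref{eqn: contain}.
In the second case the period map is constant on $Y$.
\end{proof}

\begin{example}\label{ex: examples}
(1) Let $S$ be the space of smooth hypersurfaces of degree $e\ge4$ in $\mathbb{P}^{n+1}$, $n\ge1$,
and $\LL$ be the primitive cohomology in degree $n$.
By \cite{Be}, $G$ is the identity component of the group of similitudes of the intersection form,
and its adjoint group is simple.
The group $G_{s,\ell}$ is contained in $G\otimes\Q_\ell$, and the similitude character is nontrivial on it.
So the two groups are equal as soon as $G_{s,\ell}$ contains the derived group.
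By the infinitesimal Torelli theorem, a connected subvariety with constant period map parametrizes a single isomorphism class.
Thus, up to isomorphism over $\C$, all but finitely many Hodge generic hypersurfaces
over number fields of degree $\le d$ satisfy $G_{s,\ell}=G_s\otimes\Q_\ell$.

(2) Let $S$ be a geometrically connected component of the canonical model of a Shimura variety of neat level,
attached to a $\Q$-simple adjoint group $G$ of any type.
The adjoint representation defines an arithmetic variation with generic Mumford--Tate group $G$
and immersive period map.
Hence all but finitely many Hodge generic points of degree $\le d$ have Zariski dense Galois image in $G(\Q_\ell)$.
\end{example}

\end{document}
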